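\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\proof}{\noindent{\em Proof.\ }}
\newcommand{\eop}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\la}{\langle}
\newcommand{\rr}{\rangle}

\begin{document}

\begin{flushleft}
{\Large Restriction of admissible representations to reductive subgroups}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
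{\bf Abstract}\\[2mm]
\parbox[t]{11.5cm}{\footnotesize
By means of an inductive system of chain complexes on the Bruhat--Tits building, we show that
an admissible representation of a reductive $p$-adic group, restricted to any connected
reductive subgroup, is a direct sum of finitely generated representations. In particular, a
non-zero restriction always has an irreducible quotient, which settles a problem raised by
Prasad. In characteristic zero we give criteria for finite generation in each Bernstein
component. For $GL(N)$ and its quasi-split reductive subgroups we decide exactly when this holds.}
\end{center}

\noindent{\bf 1. Lattices and compact open subgroups}

A branching law describes the irreducible quotients of a representation restricted to a subgroup.
Let $F$ be a non-archimedean local field, of any characteristic, whose residue field has order
$q$ and characteristic $p$. Let $\bG$ be a connected reductive $F$-group and $\bH$ a connected
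reductive $F$-subgroup. We write $G,H$ for the groups of $F$-points and $\fg,\fh$ for their Lie
algebras. All representations are smooth and complex. The {\em multiplicity} of an irreducible
representation $\tau$ of $H$ in a representation $(\pi,V)$ of $G$ is
$m(\pi,\tau)=\dim\Hom_H(\pi,\tau)$. The restriction $\pi|_H$ is {\em locally finitely generated}
if its part $\pi_\fs$ in each Bernstein component $\fs$ of $H$ is finitely generated.

Even when $\pi$ is irreducible, $\pi|_H$ is as a rule neither admissible nor finitely generated.
A smooth representation need not have an irreducible quotient: the
$\mathbb{C}[t,t^{-1}]$-module $\mathbb{C}(t)$ gives an example for $F^\times$. Prasad
\cite[\S1]{Pr} points out that $m(\pi,\tau)$ might therefore vanish for every $\tau$, and that
no way of excluding this is known for a general restriction problem. For unitary $\pi$ one can
use a direct integral decomposition \cite{Be3}. If the diagonal $\bH$ is spherical in
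$\bG\times\bH$ and multiplicities are finite, then $\pi|_H$ is locally finitely generated
by Aizenbud and Sayag \cite{AS}, who build on \cite{AAG}. Theorems \ref{split} and \ref{quot}
below solve the problem for every reductive $\bH$ and every admissible $\pi$.

We obtain homology as a direct limit, as do Brodzki and Plymen \cite{BP}. They compute the periodic cyclic homology
of the Schwartz algebra of $GL(N)$ in three steps. The algebra is written as a strict inductive
limit over compact open subgroups; each stage is compared with a commutative model through the
Fourier transform; and one passes to the limit with a bound on homological dimension that is
uniform in the stage. Our argument for $\pi|_H$ has a similar outline. The stages are chain complexes on the
extended building $\cB$ of $H$, all of length $\dim\cB$. The commutative model consists of
functions on $\fg^*$, and rests on the following lemma. For $H=G$, part (3) is essentially
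in \cite{AD}.

Throughout, $\lambda$ is the square of a uniformizer of $F$.

\begin{lemma}\label{lattices}
There are an $H$-invariant triangulation of $\cB$, with finitely many orbits of simplices and
with compact open stabilizers $H_\sigma$ fixing $\sigma$ pointwise, and lattices
$L_\sigma\subset\fg^*$, such that

{\rm (1)} $hL_\sigma=L_{h\sigma}$ for $h\in H$, and $L_\sigma\subset L_{\sigma'}$ when
$\sigma'$ is a face of $\sigma$;

{\rm (2)} for $y\in\fg^*$, the subcomplex $S(y)=\{\sigma: y\in L_\sigma\}$ is empty or
contractible;

{\rm (3)} the set $\Omega=\bigcup_\sigma L_\sigma$ is open and closed in $\fg^*$.
\end{lemma}
\proof Let $E$ be the sum of $\fg^*$ and a faithful representation of $\bH$. The extended
building of $GL(E)$ is the space of norms on $E$. By \cite[Theorem 2.2.1]{La} there is an
$H$-equivariant map $x\mapsto|\cdot|_x$ from $\cB$ to this space which sends each apartment
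affinely into an apartment. Fix an apartment $A$ of $\cB$. There are then linear coordinates
$y_i$ on $E$ and affine functions $a_i$ on $A$ with
\begin{equation}\label{norm}
|y|_x=\max_i |y_i|\,q^{a_i(x)},\qquad x\in A .
\end{equation}
Recall that $H$ acts properly and cocompactly on $\cB$, and that any two points of $\cB$ lie in
one $H$-translate of $A$.

The space $\cB$ is the product of a polysimplicial complex with a vector space on which $H$ acts
through a lattice of translations. So it has an invariant decomposition into polytopes. Cut these
according to the values of the closed and the open unit balls of $|\cdot|_x$; on $A$ this means
cutting along the hyperplanes $a_i(x)\in\mathbb{Z}$. Now take the barycentric subdivision. The
lattice $L_x=\{y\in\fg^*:|y|_x\le1\}$ is constant as $x$ runs over an open simplex $\sigma$, and
we call it $L_\sigma$. Then (1) follows from equivariance and continuity. By (\ref{norm}) the set
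$S(y)=\{x:|y|_x\le 1\}$ is convex, which gives (2).

Clearly $\Omega$ is open. Fix a vertex $x_0$ and $j\ge0$, and let
$y\in\Omega\cap\lambda^{-j}L_{x_0}$. Choose an apartment containing $x_0$ and a point of $S(y)$.
After translating it to $A$, we see from (\ref{norm}) that its intersection with $S(y)$ is defined
by a solvable system of linear inequalities, each of which $x_0$ violates by at most $2j$.
By Hoffman's bound \cite{Hof}, the distance from a point to the solution set of such a system is
at most a constant times the largest violation. The constant depends only on the linear parts of
the $a_i$. So $S(y)$ meets a ball about $x_0$ whose radius is independent of $y$. This ball meets
finitely many simplices. Hence $\Omega\cap\lambda^{-j}L_{x_0}$ is a finite union of lattices, and
$\Omega$ is closed. \eop

Fix a non-trivial character $\psi$ of $F$. For a subgroup $L$ of $\fg^*$ or $\fg$, let $L^\perp$
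be its annihilator under $\psi(\la\, ,\rr)$. For $f\in C_c^\infty(\fg^*)$ define
$\check f\in C_c^\infty(\fg)$ by $f(y)=\int\check f(W)\psi(\la W,y\rr)\,dW$. Let $\varphi$ be an
analytic map from a neighbourhood of $0$ in $\fg$ to $G$, with $\varphi(0)=1$ and
$d\varphi(0)=\mathrm{id}$. For large $n$ put
$$
\Op_n(f)=\int_\fg \check f(W)\,\pi(\varphi(\lambda^nW))\,dW .
$$
These operators go back to Howe \cite{Ho}; they are a simple $p$-adic form of the calculus of
Nelson and Venkatesh \cite{NV}.

\begin{lemma}\label{calculus}
Let $f,f'\in C_c^\infty(\fg^*)$, let $C\subset H$ be compact and let $L\subset\fg^*$ be a lattice.
For all $n$ beyond a bound independent of $\pi$,
$$
\Op_n(f)\Op_n(f')=\Op_n(ff'),\qquad \pi(h)\Op_n(f)\pi(h)^{-1}=\Op_n(hf)\quad(h\in C),
$$
the set $\varphi(\lambda^nL^\perp)$ is a compact open subgroup of $G$, and $\Op_n(1_L)$ is the
average over this subgroup.
\end{lemma}
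\proof In the coordinates $W\mapsto\varphi(\lambda^nW)$, multiplication and conjugation by $h$ are
$$
(W,W')\mapsto W+W'+\epsilon_n(W,W'),\qquad W'\mapsto \Ad(h)(W'+\epsilon_n(h,W')).
$$
The errors $\epsilon_n$ and their Lipschitz constants tend to $0$ uniformly on compact sets. Fix a
lattice in $\fg$ and finitely many of its cosets. For large $n$, the contraction principle shows
that $W'\mapsto W'+\epsilon_n$ maps each of these cosets isometrically onto itself. It therefore
preserves the measures $\check f\,dW'$, $\check f'\,dW'$ and $1_{L^\perp}dW'$. So the errors may be
dropped from the integrals, and both formulas follow. For the same reason
$\varphi(\lambda^nL^\perp)$ is a compact semigroup, hence a group, and the probability measure
defining $\Op_n(1_L)$ is left invariant on it. \eop

\noindent{\bf 2. Homology of the building}

By a {\em symbol module} we mean a smooth representation of $H$ with a compatible non-degenerate
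action of the algebra $C_c^\infty(\fg^*)$. Let $I$ be an $H$-set with finitely many orbits and
compact open stabilizers. Let $(D_i)_{i\in I}$ be compact open subsets of $\fg^*$ with
$hD_i=D_{hi}$. We call $P=\bigoplus_{i\in I}C^\infty(D_i)$ a {\em standard} module. It is
projective, because the functor
$$
N\mapsto\Hom(P,N)=\bigoplus_{i\in H\backslash I}(1_{D_i}N)^{H_i}
$$
is exact. A morphism between standard modules is an $H$-invariant matrix $a$ of functions
$a_{ji}\in C^\infty(D'_j\cap D_i)$, with finitely many orbits of non-zero entries. We put
$$
Q_nP=\bigoplus_{i\in I}\Op_n(1_{D_i})V,\qquad Q_na=(\Op_n(a_{ji})).
$$
Here $\Op_n$ is evaluated at one index in each orbit, and at the others by conjugation. By
Lemma \ref{calculus} this is consistent for large $n$, and at each given index it eventually agrees
with the earlier definition. Thus $Q_nP$ is a finite sum of representations of $H$ compactly
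induced from compact open subgroups. It is projective, and it is finitely generated if $V$ is
admissible.

An identity between sums of composites of morphisms amounts to finitely many orbits of identities
in $C_c^\infty(\fg^*)$. Lemma \ref{calculus} therefore gives the following principle.
\begin{quote}
$(*)$ Any finite set of identities between morphisms of standard modules is preserved by $Q_n$
for all $n$ beyond a bound independent of $\pi$.
\end{quote}

Orient the simplices of $\cB$ invariantly. By a {\em domain} we mean an $H$-invariant open and
closed subset $U$ of $\Omega$. The standard modules
$$
P_j(U)=\bigoplus_{\dim\sigma=j}C^\infty(U\cap L_\sigma)
$$
form a complex under the simplicial boundary, functions being extended by zero. It is a resolution
of $C_c^\infty(U)$. Indeed, exactness may be tested on stalks, and the stalk at $y\in U$ is the chain
complex of the contractible space $S(y)$.

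The operator $\Op_n(1_{L_\sigma})$ is the average over a compact open subgroup $K_{\sigma,n}$ of
$G$. For large $n$ we put
$$
C^n=Q_nP(\Omega)=\bigoplus_\sigma V^{K_{\sigma,n}},\qquad
V_n(U)=\sum_{x}\Op_n(1_{U\cap L_x})V\subset V,
$$
where $x$ runs over the vertices, and we write $V_n=V_n(\Omega)$. By Lemma \ref{lattices}(3),
both $\lambda\Omega$ and
$$
U_0=\Omega\setminus\lambda\Omega
$$
are domains.

When $H=G$, complexes of the type $C^n$ were introduced by Schneider and Stuhler \cite{SS}, and the
decomposition below is a form of the decomposition by depth, for which see \cite{BKV}. Meyer and
Solleveld \cite{MS} proved exactness over convex subcomplexes of the building of $G$, and
constructed projections attached to the finite ones. The building of $H$ is not in general such a
subcomplex, and we do not use these results.

\begin{theorem}\label{split}
There is an integer $n_0$ such that, for every smooth representation $V$ of $G$,

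{\rm (1)} $C^n$ is a projective resolution of the $H$-module $V_n$ for all $n\ge n_0$;

{\rm (2)} $V|_H=V_{n_0}\oplus\bigoplus_{n>n_0}V_n(U_0)$, and the partial sums are the $V_n$.

\noindent If $V$ is admissible, then every summand is finitely generated over $H$.
\end{theorem}
\proof Let $P'_j=\bigoplus_{\dim\sigma=j}C^\infty(\lambda L_\sigma)$. The stalk of the complex $P'$
at $y$ is the chain complex of $S(\lambda^{-1}y)$, so $P'$ is a projective resolution of
$C_c^\infty(\lambda\Omega)$. The inclusion $\iota:P'\to P(\lambda\Omega)$ lifts the identity of this
module. Hence it has a homotopy inverse $\rho$. We also have
$$
P(\Omega)=P(\lambda\Omega)\oplus P(U_0).
$$
All these complexes vanish above degree $\dim\cB$, so the homotopy equivalence and the decomposition
are expressed by finitely many identities. Moreover $Q_nP'=C^{n-1}$, since
$\Op_n(1_{\lambda L})=\Op_{n-1}(1_L)$. By $(*)$ there is an $n_0$ such that, for all $n>n_0$,
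$$
C^n=Q_nP(\lambda\Omega)\oplus Q_nP(U_0),
$$
and the inclusion $C^{n-1}\subset C^n$ is an $H$-equivariant homotopy equivalence onto the first
summand. Consequently
\begin{equation}\label{step}
H_j(C^n)=H_j(C^{n-1})\oplus H_j(Q_nP(U_0)),\qquad n>n_0,\quad j\ge 0.
\end{equation}

For each $\sigma$ the groups $K_{\sigma,n}$ shrink to $\{1\}$. So the union of the $C^n$ is the chain
complex of $\cB$ with constant coefficients $V$. Homology commutes with direct limits and $\cB$ is
contractible, whence
$$
\varinjlim H_0(C^n)=V,\qquad \varinjlim H_j(C^n)=0\quad(j>0).
$$
By (\ref{step}) the maps in these systems are injective from $n_0$ on. Thus $H_j(C^n)=0$ for $j>0$,
and $H_0(C^n)$ embeds in $V$ with image $V_n$. This proves (1). The embedding carries
$H_0(Q_nP(U_0))$ onto $V_n(U_0)$, so (\ref{step}) gives (2). Finally, each summand is a quotient of
some $C^n_0$, which is finitely generated when $V$ is admissible. \eop

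The same identification shows that, if a domain $U$ is the disjoint union of domains $U'$ and
$U''$, then $V_n(U)=V_n(U')\oplus V_n(U'')$ for large $n$.

\begin{theorem}\label{quot}
Let $V$ be an admissible representation of $G$. Every non-zero vector of $V$ has non-zero image in
some quotient of $V|_H$ of finite length. In particular, every non-zero $H$-subrepresentation of $V$
has an irreducible quotient, and for each irreducible $\pi$ there is an irreducible $\tau$ with
$m(\pi,\tau)\ne0$.
\end{theorem}
\proof By Theorem \ref{split} the vector has a non-zero component $v$ in a finitely generated summand
$N$. By \cite{Be2}, $N$ lies in finitely many Bernstein components, whose centre is a finitely
generated algebra $Z$, and $N^J$ is a finitely generated $Z$-module for every compact open subgroup
$J\subset H$. Take $J$ fixing $v$. Krull's intersection theorem gives a maximal ideal $\mathfrak{m}$
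and an integer $j$ with $v\notin\mathfrak{m}^jN^J=(\mathfrak{m}^jN)^J$. The quotient
$N/\mathfrak{m}^jN$ is admissible and finitely generated, hence of finite length. A subrepresentation
containing the given vector has non-zero image in it, and so has an irreducible quotient. \eop

Taking $\bH$ diagonal in $\bH\times\dots\times\bH$, we find that every finite tensor product of
irreducible representations of $H$ has an irreducible quotient. Theorem \ref{quot} extends to
disconnected reductive subgroups by Frobenius reciprocity.

\bigskip

\noindent{\bf 3. Multiplicities and wave front sets}

From now on $F$ has characteristic zero and $\pi$ has finite length. We take $\varphi=\exp$, so that
$\Op_n$ is exactly equivariant. By Theorem \ref{split}, $\pi_\fs$ is finitely generated if and only if
$V_n(U_0)_\fs=0$ for all large $n$. In that case Theorem \ref{split}(1) shows that all the spaces
$\mathrm{Ext}^i_H(\pi,\tau)$ are finite-dimensional for irreducible $\tau$ in $\fs$.

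Near $0$, the character of $\pi$ composed with $\exp$ is the Fourier transform of a linear combination
$\sum c_\cO\mu_\cO$ of invariant measures on nilpotent orbits in $\fg^*$ \cite[Theorem 16.2]{HC}. Thus,
for each $f$ and large $n$,
\begin{equation}\label{trace}
\mathrm{tr}\,\Op_n(f)=\sum_\cO c_\cO\int_\cO f(\lambda^ny)\,d\mu_\cO(y).
\end{equation}
The {\em wave front set} $\WF(\pi)$ is the closure of the union of the orbits with $c_\cO\ne0$. It is
stable under the square $\lambda$. Put
$$
\cN=\{y\in\fg^*:\ y\mbox{ and }y|_\fh\mbox{ are both nilpotent}\}.
$$
We call $y$ {\em unstable} if every homogeneous $\bH$-invariant polynomial of positive degree on
$\fg^*$ vanishes at $y$. An unstable $y\in\fg^*$ is contracted to $0$ by an $F$-rational cocharacter of
$\bH$ \cite{Ke}, so it lies in $\lambda\Omega$. Hence {\em $U_0$ contains no unstable vector}.

\begin{lemma}\label{vanish}
If a domain $U$ does not meet $\WF(\pi)\cap\cN$, then, for each $\fs$, $V_n(U)_\fs=0$ for all large $n$.
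\end{lemma}
\proof The module $V_n(U)$ is generated by the images of $\Op_n(1_{U\cap L_x})$ for finitely many
vertices $x$. By compactness, there is a lattice $D$ such that each of these sets $U\cap L_x$ is a finite
union of cosets $c=y+D$ of two kinds: either $c$ misses $\WF(\pi)$, or $c|_\fh$ contains no nilpotent
element. In the first case $\Op_n(1_c)$ is eventually an idempotent of finite rank and trace zero, by
(\ref{trace}), and so it vanishes.

For the second case we use Howe's intertwining argument \cite{Ho}. Vectors in the image of $\Op_n(1_c)$
transform under $J'=\exp(\lambda^n(D^\perp\cap\fh))$ by the character
$\xi(\exp Z)=\psi(\lambda^{-n}\la Z,y\rr)$. Choose a lattice $M\subset\fh$ such that $J=\exp M$ is a group
and every representation in $\fs$ is generated by its $J$-fixed vectors. If $\xi$ occurs in such a
representation, then $\xi$ is trivial on $J'\cap hJh^{-1}$ for some $h\in H$. Taking annihilators in
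$\fh^*$, we find that $c|_\fh$ meets $\lambda^nhM^\perp$. Choose homogeneous generators of positive degree
for the invariant polynomials on $\fh^*$. They tend to $0$ on $\lambda^nhM^\perp$, uniformly in $h$, and
they have no common zero on the compact set $c|_\fh$. So $\xi$ does not occur in $\fs$ when $n$ is large.
\eop

The Poisson bracket of polynomials on $\fg^*$ is $\{f_1,f_2\}(y)=\la[df_1(y),df_2(y)],y\rr$.

\begin{lemma}\label{bracket}
If $y\in\cN$ is not unstable, then $\{f_1,f_2\}(y)\ne0$ for some $\bH$-invariant polynomials $f_1,f_2$.
\end{lemma}
\proof We may work over $\bar F$. Brackets of invariants are invariant, so we may replace $y$ by a point
of the closed orbit in the closure of $\bH y$. It still lies in $\cN$, and its stabilizer $R$ in $\bH$ is
reductive. Put $\omega(W,W')=\la[W,W'],y\rr$, and let $\fh^\omega\subset\fg$ be the orthogonal of $\fh$
for $\omega$. This is the conormal space to $\bH y$ at $y$. If $I$ is the ideal of the orbit, then
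$I^{\bH}\to(I/I^2)^{\bH}$ is surjective. So the differentials at $y$ of invariant polynomials make up
exactly $(\fh^\omega)^R$.

Suppose all brackets of invariants vanish at $y$. Let $f$ be a homogeneous invariant and $W=df(y)$. The
$R$-invariant functional $\omega(W,\cdot)$ vanishes on $(\fh^\omega)^R$, hence on $\fh^\omega$. Therefore
$W=Z+X$, with $Z\in\fh$ and $X$ in the radical of $\omega$, which is the centralizer of $y$. Since
$W\in\fh^\omega$, we have $\omega(Z,\fh)=0$, so $Z$ centralizes $y|_\fh$. A nilpotent functional on a
reductive Lie algebra vanishes on its centralizer. Euler's identity now gives
$$
(\deg f)\,f(y)=\la W,y\rr=\la Z,y|_\fh\rr+\la X,y\rr=0,
$$
and $y$ is unstable. \eop

\begin{lemma}\label{heis}
Let $f_1,f_2$ be $\bH$-invariant polynomials, and let $U$ be a domain on which $\psi(\{f_1,f_2\})$ has the
constant value $\zeta$. For all large $n$, the $H$-module $V_n(U)$ has automorphisms $T_1,T_2$ with
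$T_1T_2=\zeta T_2T_1$.
\end{lemma}
\proof Let $\Sigma$ be a finite subcomplex containing a simplex from each orbit. Choose a lattice
$\Lambda\subset\fg$ so small that $\exp$ is defined on it, $[\Lambda,\Lambda]\subset p^2\Lambda$, and
$L=\Lambda^\perp$ contains $L_\sigma$ for all $\sigma\in\Sigma$. The sets $K_j=\exp(\lambda^j\Lambda)$,
$j\ge0$, are normal subgroups of $K_0$. For $X\in\lambda^i\Lambda$ and $X'\in\lambda^j\Lambda$, with
$i,j\ge0$, the Campbell--Hausdorff formula gives
$$
\exp(X+\lambda^j\Lambda)=\exp(X)K_j,\qquad \exp X\exp X'\in\exp(X+X')K_{i+j}.
$$
Say that a function has {\em level} $a$ if it is supported in $L$ and invariant under $\lambda^aL$. For
$0\le a\le n$ such a function is a linear combination of the functions
$\chi_X(y)=\psi(\lambda^{-n}\la X,y\rr)1_L(y)$ with $X\in\lambda^{n-a}\Lambda$, and
$\Op_n(\chi_X)=\pi(\exp X)\Op_n(1_L)$. Hence
\begin{equation}\label{levels}
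\Op_n(f)\Op_n(f')=\Op_n(ff')\quad\mbox{if $f,f'$ have levels $a,a'$ with $a+a'\le n$.}
\end{equation}

Put $m_1=\lfloor n/2\rfloor$, $m_2=n-m_1$ and
$$
T_{i,\sigma}=\Op_n\bigl(\psi(\lambda^{-m_i}f_i)\,1_{U\cap L_\sigma}\bigr).
$$
This family is $H$-equivariant, so identities need only be checked for $\sigma\in\Sigma$. For such
$\sigma$ the function shown has level $n/2+O(1)$, while $1_{U\cap L_\sigma}$ has level $O(1)$. By
(\ref{levels}), for large $n$, $T_{i,\sigma}$ preserves $\Op_n(1_{U\cap L_\sigma})V$ and agrees there with
$T_{i,\sigma'}$ for each face $\sigma'$. So we obtain endomorphisms $T_1,T_2$ of the complex $Q_nP(U)$.

Let $b=\lfloor n/3\rfloor$ and split $U\cap L_\sigma$ into cosets $c=y+\lambda^bL$. By (\ref{levels}), the
space $\Op_n(1_{U\cap L_\sigma})V$ is the direct sum of the spaces $V_c=\Op_n(1_c)V$, and each of these is
stable under $T_{i,\sigma}$. Put $W_i=df_i(y)$ and $X_i=\lambda^{n-m_i}W_i$. The $W_i$ stay in a compact set
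independent of $n$ and $c$. As $2b-m_i\to\infty$, Taylor's formula shows that $\psi(\lambda^{-m_i}f_i)$ is
a non-zero multiple of $\chi_{X_i}$ on $c$. Therefore $T_{i,\sigma}$ acts on $V_c$ as a non-zero multiple of
$\pi(\exp X_i)$. For large $n$ the commutator of $\exp X_1$ and $\exp X_2$ lies in
$\exp(\lambda^n[W_1,W_2])K_n$. It acts on $V_c$ by the scalar $\psi(\la[W_1,W_2],y\rr)=\zeta$. Thus
$T_1,T_2$ are invertible and satisfy the required relation. Now pass to $H_0$. \eop

\begin{theorem}\label{criterion}
Let $F$ have characteristic zero and let $\pi$ have finite length.

{\rm (1)} For each Bernstein component $\fs$ of $H$, the module $\pi_\fs$ is finitely generated if and only
if $m(\pi,\tau)$ is bounded as $\tau$ runs over the irreducible representations in $\fs$.

{\rm (2)} If every element of $\WF(\pi)\cap\cN$ is unstable, then $\pi|_H$ is locally finitely generated.
\end{theorem}
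\proof (1) If $\pi_\fs$ is generated by $r$ vectors fixed by a compact open subgroup $J$, then
$m(\pi,\tau)\le r\dim\tau^J$. This is bounded by Bernstein's uniform admissibility theorem \cite{Be1}.

Conversely, suppose $m(\pi,\tau)<p^k$ for all irreducible $\tau$ in $\fs$. Let $\zeta$ be a primitive
$p^k$-th root of unity; it is a value of $\psi$. Let $y\in U_0\cap\cN$. By Lemma \ref{bracket}, after
rescaling $f_2$, there are invariants with $\psi(\{f_1,f_2\}(y))=\zeta$. This equation defines a domain in
$U_0$ containing $y$. Since $U_0$ is the union of the $H$-translates of a compact set, finitely many such
domains cover $U_0\cap\cN$. So $U_0$ is a disjoint union of domains $U_1,\dots,U_r,U'$, where Lemma
\ref{heis} applies to each $U_i$ and $U'$ misses $\cN$.

Take $n$ large. Then $V_n(U')_\fs=0$ by Lemma \ref{vanish}. If $V_n(U_i)_\fs\ne0$, then this finitely
generated module has an irreducible quotient $\tau$. The space $\Hom_H(V_n(U_i),\tau)$ has finite dimension
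$d>0$, and $d\le m(\pi,\tau)$ because $V_n(U_i)$ is a summand of $V$. Taking determinants on this space in
$T_1T_2=\zeta T_2T_1$ gives $\zeta^d=1$. So $d\ge p^k$, a contradiction. Hence $V_n(U_0)_\fs=0$ for all
large $n$.

(2) The hypothesis implies that Lemma \ref{vanish} applies to $U_0$. \eop

For real groups, Aizenbud and Gourevitch \cite[\S1.2]{AG} used holonomic $D$-modules to bound the
multiplicities in restrictions of small representations; see also Kitagawa \cite{Ki}. They ask for
non-archimedean analogues in \cite[\S1.6]{AG}. The next theorem has the geometric hypothesis of their
result. Let $\fb$ be a Borel subalgebra of $\fh\otimes\bar F$, with annihilator $\fb^\perp$ in
$\fg^*\otimes\bar F$. For a parabolic subgroup $\bP$ of $\bG$ over $\bar F$, let $\cO_\bP$ be its
Richardson orbit.

\begin{theorem}\label{small}
Suppose that every $\bG(\bar F)$-orbit $\cO$ meeting $\WF(\pi)$ satisfies
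$\dim(\cO\cap\fb^\perp)\le\frac12\dim\cO$. Then $\pi|_H$ is locally finitely generated. This holds, in
particular, if $\WF(\pi)\subset\overline{\cO_\bP}$ and $\bG/\bP$ is a spherical $\bH$-variety.
\end{theorem}
\proof The set $Y=\cO\cap\fb^\perp$ is the zero fibre of the moment map of a solvable group acting on the
symplectic variety $\cO$. Such a fibre is coisotropic \cite[Theorem 1.5.7]{CG}, so here it is Lagrangian or
empty. Let $f$ be a homogeneous $\bH$-invariant polynomial of positive degree. Its Hamiltonian vector field
annihilates the equations of $Y$. It therefore preserves the radical of the ideal they generate, and is
tangent to $Y$ at smooth points. Since $Y$ is Lagrangian, $df$ vanishes along $Y$. So $f$ is constant on
each irreducible component. The components are stable under scaling, so $f=0$ on $Y$. Every element of
$\WF(\pi)\cap\cN$ is $\bH(\bar F)$-conjugate to an element of $\fb^\perp$, and Theorem \ref{criterion}(2)
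applies.

If $\bG/\bP$ is $\bH$-spherical, then a Borel subgroup of $\bH$ has finitely many orbits on it. By
\cite[Theorem B]{AG} this is equivalent to the dimension inequality for all
$\cO\subset\overline{\cO_\bP}$. \eop

The resulting bound on multiplicities depends on the Bernstein component. We do not obtain a bound valid
for all $\tau$ at once, as \cite{AG} does over $\mathbb{R}$.

\bigskip

\noindent{\bf 4. Restriction from $GL(N)$}

For general linear groups Theorem \ref{small} has a converse. It comes from a growth estimate valid for every
$G$. Let $\Lambda$ and $K_m=\exp(\lambda^m\Lambda)$ be as in the proof of Lemma \ref{heis}.

\begin{lemma}\label{growth}
If $\pi|_H$ is locally finitely generated and $J$ is a compact open subgroup of $H$, then
$\dim(V^J\cap V^{K_m})=O(m^{\dim\cB})$.
\end{lemma}
\proof Only finitely many Bernstein components have $J$-fixed vectors, so $V^J\subset V_n$ for some
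$n\ge n_0$. The projection $V_j\to V_{j-1}$ of Theorem \ref{split} is obtained by applying $Q_j$ to one
fixed morphism, namely $P(\Omega)\to P(\lambda\Omega)$ followed by $\rho$. So there is a constant $C$,
independent of $j$, such that it maps $V^{K_{x,j}}$ into the sum of the $V^{K_{x',j-1}}$ with
$d(x,x')\le C$.

Fix a vertex $x_0$ and an integer $m_0\ge n$ with $K_{x_0,m+m_0}\subset K_m$ for all $m\ge0$. A vector of
$V^J\cap V^{K_m}$ equals its own projection from $V_{m+m_0}$ to $V_n$. It therefore lies in
$$
\sum_{d(x,x_0)\le C(m+m_0)}e_JV^{K_{x,n}},
$$
where $e_J$ is the average over $J$. The terms have bounded dimension and depend only on the $J$-orbit of
$x$. Each $H_{x_0}$-orbit meets a fixed apartment through $x_0$, so there are $O(m^{\dim\cB})$ such
$J$-orbits. \eop

Let $\bG$ be a product of general linear groups over $F$ and let $\pi$ be irreducible. By M{\oe}glin and
Waldspurger \cite[II.2]{MW}, $\WF(\pi)$ is the closure of a single orbit $\cO_\pi$. This is the set of
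$F$-points of the Richardson orbit of a parabolic $F$-subgroup $\bP_\pi$. For example, $\bP_\pi$ is a Borel
subgroup when $\pi$ is generic.

\begin{theorem}\label{GL}
Let $F$ have characteristic zero, let $\bG$ be a product of general linear groups, and let $\bH$ be a
quasi-split connected reductive subgroup. For an irreducible representation $\pi$ of $G$ the following are
equivalent:

{\rm (1)} $\pi|_H$ is locally finitely generated;

{\rm (2)} $m(\pi,\tau)$ is bounded on each Bernstein component of $H$;

{\rm (3)} $\bG/\bP_\pi$ is a spherical $\bH$-variety.
\end{theorem}
\proof By Theorems \ref{criterion} and \ref{small}, it remains to show that (1) implies (3). Write
$X=(\bG/\bP_\pi)(F)$. The local character expansion of $C^\infty(X)$ has the single term $\cO_\pi$
\cite{Ho}. Shrink $\Lambda$ so that the expansions of $\pi$ and of $C^\infty(X)$ both hold on it. Put
$J_r=\exp(\lambda^r(\Lambda\cap\fh))$ and $\Lambda_k=(\Lambda\cap\fh)+\lambda^k\Lambda$. Then
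$J_rK_{r+k}=\exp(\lambda^r\Lambda_k)$, and the homogeneity of the measures $\mu_\cO$ gives
$$
\dim V^{J_rK_{r+k}}=\sum_\cO c_\cO\,|\lambda|^{-r\dim\cO/2}\,\mu_\cO(\Lambda_k^\perp).
$$
For each $r$ the left side is $O(k^{\dim\cB})$ by Lemma \ref{growth}. All orbits other than $\cO_\pi$ that
occur have smaller dimension. Taking $r=0,\dots,\frac12\dim\cO_\pi$ and inverting a Vandermonde matrix, we
obtain $\mu_{\cO_\pi}(\Lambda_k^\perp)=O(k^{\dim\cB})$. The same formula for $C^\infty(X)$ now shows that
$J_0K_k$ has $O(k^{\dim\cB})$ orbits on $X$. This estimate persists for $JK_k$, where $J$ is any open subgroup
of $J_0$.

Suppose that (3) fails. Let $B$ be the group of points of a Borel $F$-subgroup of $\bH$, and let $\bar N$ be
the unipotent radical of an opposite Borel subgroup. By Rosenlicht's theorem there is a non-constant
$B$-invariant rational function $f$ on $\bG/\bP_\pi$, defined over $F$. Choose a non-empty compact open set
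$X_0\subset X$ on which $f$ is regular and submersive. Choose $J\subset J_0$ with
$J=(J\cap B)(J\cap\bar N)$. There are an element $a$ of the common torus of the two Borel subgroups, and an
integer $C$, such that for all large $j$
$$
a^{-j}(J\cap\bar N)a^j\subset K_j,\qquad a^{-j}K_{Cj}a^j\subset K_j .
$$
Let $x,x'\in X_0$. If $a^jx$ and $a^jx'$ lie in one orbit of $JK_{Cj}$, then $x'\in BK_jx$, and so
$|f(x)-f(x')|=O(|\lambda|^j)$, uniformly in $x,x'$. Since $f(X_0)$ is open in $F$, the group $JK_{Cj}$ has at
least $c|\lambda|^{-j}$ orbits on $X$, for some $c>0$. This contradicts the polynomial estimate. \eop

In particular, the tensor product of two irreducible representations $\pi_1,\pi_2$ of $GL(N,F)$ is locally
finitely generated exactly when $GL(N)/\bP_{\pi_1}\times GL(N)/\bP_{\pi_2}$ is spherical. These pairs of
parabolic subgroups are listed in \cite{St}.

\end{document}
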